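# Entanglement of several intervals in critical fermion and spin chains: a proof of the conformal field theory formulas

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study ground states of translation invariant quadratic fermion chains, and of the spin chains obtained from them by the Jordan–Wigner transformation. For fermions we determine every Rényi entropy of any number of intervals up to o(1), and prove the Möbius covariance of the constant term conjectured by Ares, Esteve, Falceto and de Queiroz. For critical spin chains, including Ising and XX, we derive the Calabrese–Cardy–Tonni theta-function formula from the lattice, in every genus. We also prove that their von Neumann mutual information has a universal, conformally invariant scaling limit.

## 1. Results

### 1.1 Setting

Place an even number $d$ of Majorana operators at each site of $\mathbb Z$, with $\{\gamma_a,\gamma_b\}=2\delta_{ab}$. Let
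$$H=\tfrac14\sum h_{ab}\gamma_a\gamma_b,$$
where $h$ is translation invariant, Hermitian and purely imaginary. We assume only that its symbol $h(\theta)$ is real analytic and that $\det h(\theta)\not\equiv0$. This covers every finite-range chain without a flat zero-energy band.

The ground state $\omega$ is the quasi-free state with $\omega(\gamma_a\gamma_b)=2P_{ba}$, where $P=1_{h<0}$. It satisfies $\bar P=1-P$.

By Rellich's theorem, $h(\theta)$ has locally analytic eigenvalues and eigenprojections. Hence the symbol $p(\theta)$ of $P$ is piecewise analytic, with jumps at finitely many *Fermi points* $\theta_k$, and the projections $p(\theta_k\pm0)$ commute. Put
$$J_k=p(\theta_k+0)-p(\theta_k-0),\qquad r_k=\operatorname{rank}J_k,\qquad c=\tfrac14\sum_k r_k .$$
The nonzero eigenvalues of the $J_k$ are $\pm1$. Since $\sum\operatorname{tr}J_k=0$, each sign occurs $N=2c$ times in total. The critical Ising chain has $c=\frac12$, and the XX chain has $c=1$.

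Fix $\xi_1<\dots<\xi_{2m}$, and take $x_j\in\mathbb Z+\frac12$ with $x_j/L\to\xi_j$ as $L\to\infty$. Set
$$X=\bigcup_{j=1}^m(x_{2j-1},x_{2j}),\qquad \Lambda(X)=-\sum_{i<j}(-1)^{i+j}\log(x_j-x_i).$$

Let $\rho^{\rm F}$ be the reduced density matrix of the fermions in $X$. Let $\rho^{\rm S}$ be that of the spins in $X$, in the $\mathbb Z_2$-symmetric state corresponding to $\omega$. Their Rényi entropies are $S^{\rm F}_\alpha$ and $S^{\rm S}_\alpha$, with $\alpha=1$ the von Neumann entropy. They agree for $m=1$. For $m\ge2$, $\rho^{\rm S}$ is in general not Gaussian.

### 1.2 Theorems

**Theorem A (fermions).** For every $\alpha>0$ there is a constant $C_\alpha(p)$, independent of $m$ and $\xi$, such that
$$S^{\rm F}_\alpha(X)=\frac c6\Big(1+\frac1\alpha\Big)\Lambda(X)+m\,C_\alpha(p)+o(1).$$
The constant is given by (6) below. If $\mu$ is the map of angles induced by $z\mapsto\frac{z\cosh\zeta+\sinh\zeta}{z\sinh\zeta+\cosh\zeta}$, then
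$$C_\alpha(p\circ\mu^{-1})=C_\alpha(p)+\frac{\alpha+1}{24\alpha}\sum_k r_k\log\mu'(\theta_k).$$

For an integer $n\ge2$, let $\Sigma$ be the compact Riemann surface
$$y^n=\prod_{j=1}^m\frac{x-\xi_{2j-1}}{x-\xi_{2j}},$$
of genus $g=(n-1)(m-1)$. Let $\Theta[e]$ denote its theta constant with characteristic $e$. Let $e_0$ be the spin structure of the fermionic replica construction, defined in §4.3. It is even, so a homology basis can be chosen with $e_0=0$.

**Theorem B (spins, theta formula).** If $c>0$, then for all integers $n,m\ge2$,
$$\lim_{L\to\infty}\frac{\operatorname{Tr}(\rho^{\rm S})^n}{\operatorname{Tr}(\rho^{\rm F})^n}=\frac1{2^g}\sum_e\left|\frac{\Theta[e]}{\Theta[e_0]}\right|^{2c},$$
where the sum runs over the $4^g$ half-integer characteristics.

**Theorem C (spins, von Neumann entropy).** If $c>0$, the limit
$$\Delta_c(\xi)=\lim_{L\to\infty}\big(S_1^{\rm S}(X)-S_1^{\rm F}(X)\big)$$
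exists. It depends only on $c$ and the cross-ratios of $\xi$.

For example, take two intervals, with cross-ratio $x=\frac{(\xi_2-\xi_1)(\xi_4-\xi_3)}{(\xi_3-\xi_1)(\xi_4-\xi_2)}$. For $n=2$ the limit in Theorem B is $\frac12(1+x^{c/2}+(1-x)^{c/2})$. The mutual information of the two spin blocks tends to $-\frac c3\log(1-x)-\Delta_c(x)$.

### 1.3 Previous results and what is new

**Predictions.** The form of Theorem A comes from conformal field theory [4, 5]. Its several-interval lattice version was conjectured in [3]. Möbius invariance for gapped chains was found in [1], and the critical transformation law was conjectured in [2].

For $c=\frac12$ and $c=1$, Theorem B is the prediction of Calabrese, Cardy and Tonni [6], extended to all $m$ in [7]. (For $c=1$ it is in the fermionic form used in [9].) Fagotti and Calabrese [8] wrote the lattice moments as signed sums of Gaussian traces. Coser, Tonni and Calabrese [9] matched the terms with spin structures, using path integrals and numerics.

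**Mathematical results.**

- For one interval, the constant has been computed for scalar critical symbols [10] and for a class of gapped chains [11].
- Basor, Ehrhardt and Virtanen [12] proved asymptotics for block Toeplitz determinants with jumps. Their result concerns one interval and spectral parameters outside the spectrum, whereas entropy functions are singular at its endpoints.
- Two intervals separated by a single site are treated in [13].
- In the continuum, the leading logarithm is known for rough test functions [14], and the mutual information of chiral free fermions was established in [15].
- Theta constants have been obtained for dimers on Riemann surfaces [16].

To my knowledge, Theorem A was open in this generality, and Theorems B and C were open even for the Ising and XX chains. I do not obtain a closed formula for $\Delta_c$, and I do not treat noninteger $\alpha$ for several spin blocks.

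## 2. Proof of Theorem A

### 2.1 Singular test functions

Call $F:[0,\infty)\to\mathbb R$ *admissible* if $F(s)=\int_0^sF'$ with $F'\in L^r_{\rm loc}[0,\infty)$ for some $r>1$. For a compact operator $A$ with singular values $s_j(A)$, put
$$n_A(s)=\#\{j:s_j(A)>s\},\qquad \Phi_F(A)=\sum_jF(s_j(A))=\int F'n_A .$$

Call a family of operators *tame* if $\sum s_j^q$ is uniformly bounded for each $q>0$. Tameness is preserved by finite sums and by multiplication with uniformly bounded operators. A bounded family of Schwartz kernels, restricted to arbitrary products of intervals, is tame.

Call a family of functions *controlled* if it has common compact support and is bounded in every $L^t$, $t<\infty$.

**Lemma 1.**

(a) For $0<q\le1$, $\ \|n_A-n_B\|_{L^{1/q}}\le\sum_js_j(A-B)^q$.

(b) Let $f_L$ be controlled. Suppose $\int F'f_L$ converges for all $F=s^{2k}$, $k\ge1$, or for all $F=\log(1+bs^2)$, $b>0$. Then it converges for every admissible $F$, and the limit is determined by its values on either family.

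*Proof.* (a) If $A-B$ has rank one and norm $s$, then $|n_A-n_B|\le1$ by interlacing, and $\int|n_A-n_B|\le s$ by Mirsky's inequality. This proves the rank-one case. Sum over the Schmidt expansion of $A-B$ and use Fatou's lemma. (Compare the spectral shift bound in [18].)

(b) The derivatives of either family span a dense subspace of $L^r[0,M]$. ∎

Let $C_X=i[P,1_X]$. Each eigenvalue $\nu$ of $1_XP1_X$ contributes two singular values $\sqrt{\nu(1-\nu)}$ to $C_X$. The standard entropy formula for quasi-free states therefore reads
$$S^{\rm F}_\alpha=\tfrac14\Phi_{F_\alpha}(C_X),\qquad F_\alpha\big(\sqrt{\nu(1-\nu)}\big)=\frac{\log(\nu^\alpha+(1-\nu)^\alpha)}{1-\alpha},\tag{1}$$
with the usual limit at $\alpha=1$. Extended as a constant beyond $\frac12$, $F_\alpha$ is admissible for every $\alpha>0$.

### 2.2 Separating the Fermi points

Let $\theta$ range over an interval of length $2\pi$ whose ends are not Fermi points. In momentum space, $C_X$ has kernel $e_X(\theta-\theta')K(\theta,\theta')$, where
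$$e_X(t)=\sum_j(-1)^{j-1}e^{-ix_jt},\qquad K(\theta,\theta')=\frac{p(\theta)-p(\theta')}{4\pi\sin\frac{\theta-\theta'}2}.$$

We treat in parallel the *sine model* on $L^2(\mathbb R)$, with symbol $p^{\sin}=1_{[-1,1]}$. For it the denominator is $2\pi(\theta-\theta')$, and $c=\frac12$.

Fix a small $\delta>0$. Define $K^\delta(\theta,\theta')=J_k/(2\pi|\theta-\theta'|)$ when $\theta,\theta'$ are within $\delta$ of $\theta_k$ and on opposite sides of it. Set $K^\delta=0$ otherwise.

**Claim.** $K-K^\delta$ is tame, and its kernel is bounded by $f(\theta)f(\theta')$ for some $f\in L^2$.

Cut the momentum interval at the points $\theta_k$ and $\theta_k\pm\delta$. On a product of two pieces the kernel is smooth up to the boundary, unless the pieces meet at some $\theta_k$. In that case it has the form $b(s,t)/(s+t)$, where $s,t$ are the distances to $\theta_k$, $b$ is smooth, and $b(0,0)=0$. This is bounded. In the coordinates $s=e^u$, $t=e^v$ it becomes
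$$\frac{b(e^u,e^v)}{2\cosh\frac{u-v}2},$$
which decays exponentially with all its derivatives for $u,v\le\log\delta$. On the unbounded pieces of the sine model the kernel is $O(1/|\theta|)$, and the substitution $|\theta|=e^u$ works in the same way. This proves the claim.

Let $C_X^\delta$ have kernel $e_XK^\delta$. Let $K_\varepsilon$ and $K_\varepsilon^\delta$ be the compressions of $K$ and $K^\delta$ to the complement of the arcs $|\theta-\theta_k|<\varepsilon$. We show that for each admissible $F$ there is a number $\kappa_F(p)$ with
$$\Phi_F(K_\varepsilon)-\Phi_F(K_\varepsilon^\delta)\xrightarrow[\varepsilon\to0]{}\kappa_F(p),\qquad \Phi_F(C_X)-\Phi_F(C_X^\delta)\xrightarrow[L\to\infty]{}2m\,\kappa_F(p).\tag{2}$$

First take $F=s^{2k}$, and consider, with cyclic indices,
$$\Psi(t_1,\dots,t_{2k})=\operatorname{tr}\prod_iK(t_i,t_{i+1})-\operatorname{tr}\prod_iK^\delta(t_i,t_{i+1}).$$
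This function is integrable. Indeed, after telescoping, each term has one factor bounded by $f\otimes f$. The absolute values of the other factors are kernels of bounded operators, by Hilbert's inequality. Dominated convergence gives the first limit, with $\kappa_F=\int\Psi$.

The second difference equals $\int\Psi\prod_ie_X(t_i-t_{i+1})$. Expand the product. The $2m$ terms that use the same $x_j$ in every factor equal $1$. All other terms oscillate with frequency tending to infinity, and the Riemann–Lebesgue lemma gives the second limit.

Finally, $C_X-C_X^\delta$ is a signed sum of $2m$ unitary conjugates of $K-K^\delta$, so it is tame. Lemma 1 extends (2) to all admissible $F$.

### 2.3 The logarithmic term

In logarithmic coordinates, the operator with kernel $1/(2\pi(s+t))$ on $(a,ae^\ell)$ becomes the operator $W_\ell$ on $(0,\ell)$ with kernel $w(u-v)$. Here
$$w(u)=\frac1{4\pi\cosh(u/2)},\qquad \hat w(y)=\frac1{2\cosh\pi y}.$$

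The off-diagonal blocks created by splitting $(0,\ell+\ell')$ at $\ell$ are tame. So $n_{W_{\ell+\ell'}}-n_{W_\ell}-n_{W_{\ell'}}$ is controlled, as is $n_{W_\ell}$ for $\ell\le1$. A locally bounded map into a Banach space that is additive up to bounded error is linear up to bounded error (Hyers). Hence $n_{W_\ell}-\ell n_*$ is controlled, where $n_*=\lim 2^{-j}n_{W_{2^j}}$.

With $v_0=v_{2k}=0$ we have
$$\operatorname{Tr}W_\ell^{2k}=\int\big(\ell-\operatorname{diam}\{v_i\}\big)_+\prod_{i=1}^{2k} w(v_i-v_{i-1})\,dv_1\cdots dv_{2k-1}.$$
By dominated convergence and Lemma 1, for every admissible $F$,
$$\Phi_F(W_\ell)-\ell I(F)\ \text{ converges},\qquad I(F):=\frac1{2\pi}\int F(\hat w(y))\,dy=\int F'n_* .\tag{3}$$
The substitution $\nu=(1+e^{2\pi y})^{-1}$ gives $I(F_\alpha)=\frac1{24}(1+\frac1\alpha)$.

The singular values of $K_\varepsilon^\delta$ are those of $W_{\log(\delta/\varepsilon)}$, repeated $2\sum r_k=8c$ times. By (2) and (3), the renormalized trace
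$$\mathcal R_F(p)=\lim_{\varepsilon\to0}\Big[\Phi_F(K_\varepsilon)-8c\,I(F)\log\tfrac1\varepsilon\Big]$$
exists. Moreover, $\mathcal R_F(p)-\kappa_F(p)$ is $c$ times a number independent of $p$.

Likewise, the singular values of $C_X^\delta$ are those of the kernel $e_X(s+t)/(2\pi(s+t))$ on $(0,\delta)^2$, repeated $8c$ times. Comparing (2) for the two models gives
$$\Phi_F(C_X)=2c\,\Phi_F(C_X^{\sin})+2m\big(\mathcal R_F(p)-2c\,\mathcal R_F(p^{\sin})\big)+o(1).\tag{4}$$

**Lemma 2.** The family $n_{C_X^{\sin}}-8\Lambda(X)n_*$ is controlled.

*Proof.* Dilate the kernel $e_X(s+t)/(2\pi(s+t))$ to $(0,\delta L)^2$. Its part on $(0,1)^2$ is uniformly smooth, because $e_X(0)=0$. Its parts with exactly one variable below $1$ are sums of modulated off-diagonal blocks as above. All these parts are tame.

What remains is $\sum_j\pm E_jAE_j$. Here $A\cong W_{\log\delta L}$ has kernel $1/(2\pi(s+t))$ on $(1,\delta L)^2$, and $E_j$ is multiplication by $e^{-isx_j/L}$ on $L^2(\mathbb R)$.

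Let $Z$ project onto the frequencies in $[-\varrho,\varrho]$, where $0<2\varrho<\min(\xi_{j+1}-\xi_j)$. The distributional derivative of $Af$ consists of two boundary delta functions and the image of $f$ under the kernel $-1/(2\pi(s+t)^2)$. This kernel is tame on $(1,\infty)^2$, as logarithmic coordinates show. The operator $(1-Z)(d/ds)^{-1}$ is bounded and maps delta functions into $L^2$. Hence $(1-Z)A$ is tame, and so is $A-ZAZ$.

For large $L$ the operators $E_jZAZE_j$ have mutually orthogonal ranges, and so do their adjoints. Their signed sum therefore has the singular values of $ZAZ$, repeated $2m$ times. By Lemma 1(a), $n_{C_X^{\sin}}-8m\,n_{W_{\log\delta L}}$ is controlled. Since $\Lambda=m\log L+O(1)$, the lemma follows. ∎

### 2.4 Conclusion

We use the theorem of Basor and Widom, in the form proved by Charlier [17], which is locally uniform in the rescaled endpoints. For real $u$,
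$$\log\det\big(1+(e^u-1)1_XP^{\sin}1_X\big)=\frac{u|X|}\pi+\frac{u^2}{2\pi^2}\Lambda(X)+m\beta(u)+o(1),$$
where $\beta(u)$ depends only on $u$.

Add the formulas for $u$ and $-u$, and use
$$(1+(e^u-1)\nu)(1+(e^{-u}-1)\nu)=1+4\sinh^2(u/2)\,\nu(1-\nu).$$
For $F=\log(1+bs^2)$ this yields
$$\Phi_F(C_X^{\sin})=8I(F)\Lambda(X)+m\,\beta_F+o(1),\tag{5}$$
with $\beta_F$ independent of $m$ and $\xi$. The coefficient of $\Lambda$ is forced by Lemma 2. Lemmas 1 and 2 extend (5) to all admissible $F$.

Equations (1), (4) and (5) give the expansion in Theorem A, with
$$C_\alpha(p)=\tfrac12\mathcal R_{F_\alpha}(p)+c\,\upsilon_\alpha,\qquad \upsilon_\alpha=\tfrac12\beta_{F_\alpha}-\mathcal R_{F_\alpha}(p^{\sin}).\tag{6}$$

For the transformation law, use
$$\sin\tfrac{\mu(\theta)-\mu(\theta')}2=\sqrt{\mu'(\theta)\mu'(\theta')}\,\sin\tfrac{\theta-\theta'}2 .$$
It shows that $K_\varepsilon$ for $p\circ\mu^{-1}$ is unitarily equivalent to $K$ for $p$ with different arcs removed. These extend a distance $(1+o(1))\varepsilon/\mu'(\theta_k)$ on each side of $\theta_k$.

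The first limit in (2) holds for such arcs, with the same proof. Dropping the factors $1+o(1)$ changes $K^\delta_\varepsilon$ by a tame family of norm $o(1)$, which is negligible by Lemma 1(a). Thus the $2r_k$ copies of $W_\ell$ at $\theta_k$ have $\ell$ increased by $\log\mu'(\theta_k)$. By (3), $\mathcal R_F$ increases by $2I(F)\sum r_k\log\mu'(\theta_k)$. This proves Theorem A. ∎

## 3. The one-particle scaling limit

Partition the momentum circle into arcs, symmetrically under $\theta\mapsto-\theta$, with one $\theta_k$ inside each arc. If there are no Fermi points, use $\theta_1=0$ with $J_1=0$. On the $k$-th arc substitute $\theta=\theta_k+y/L$.

This embeds $\ell^2(\mathbb Z;\mathbb C^d)$ isometrically in $\bigoplus_kL^2(\mathbb R;\mathbb C^d)$, with $y$ as the Fourier variable. Lattice conjugation extends to a conjugation independent of $L$, and we call an operator *real* if it commutes with it. We extend lattice operators by zero, and understand all convergence in this fixed space.

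Let $\Pi$ be the projection onto $y>0$, that is, onto the Hardy space $H_+$ of the upper half-plane. Put $H_-=H_+^\perp$. Then $P$ converges strongly to
$$P_\infty=\bigoplus_k\big(\Pi\,p(\theta_k+0)+\Pi^\perp p(\theta_k-0)\big).$$

The limit space has two parts, both invariant under conjugation. On the *chiral part*, $P_\infty=\Pi^{\oplus N}\oplus(\Pi^\perp)^{\oplus N}$, with ordinary conjugation in position space. This part depends only on $N$. On the *trivial part*, $P_\infty$ is a constant matrix.

A *smooth multiplier* is a constant plus a $C_c^\infty$ function $\varphi$, possibly with values in matrices acting on an additional index. On the lattice it is evaluated at $x/L$.

**Lemma 3.** Smooth multipliers, and the indicator functions of the intervals $(x_j,x_{j+1})$, converge strongly to their continuum counterparts. For a smooth multiplier $\varphi$, the commutator $[P_\infty,\varphi]$ is trace class, and
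$$\big\|[P,\varphi]-[P_\infty,\varphi]\big\|_2=O(L^{-1/2}),\qquad \|[P,1_X]\|_2=O(\sqrt{\log L}).$$

*Proof.* For $\varphi\in C_c^\infty$, the momentum kernel of $\varphi(x/L)$ is $\frac L{2\pi}\sum_l\hat\varphi(L(\theta-\theta'+2\pi l))$. This gives strong convergence. Indicator functions follow by squeezing them between smooth functions.

Let $t$ be the distance from $\theta$ to $\theta'$ on the circle. For small $t$, the difference $p(\theta)-p(\theta')$ is $\pm J_k+O(t)$ if $\theta_k$ lies between the two points, and $O(t)$ otherwise. So, apart from rapidly decreasing tails, the two commutator kernels differ by $O(Lt(1+Lt)^{-3})$. The square of this has integral $O(1/L)$.

The nonzero blocks of $[\Pi,\varphi]$ are Schwartz kernels on a quadrant, hence trace class. The last estimate follows from $P_{xx'}=O(1/|x-x'|)$. ∎

We shall repeatedly use that convergence in a Schatten norm is preserved under multiplication by operators that converge strongly together with their adjoints.

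## 4. Proof of Theorem B

### 4.1 Replicas

For $1\le i<m$, let $b_i\in\{0,1\}$ be the fermion parity of the $i$-th gap of $X$. Let $a_i$ be the total parity of the intervals to the right of that gap. Put $\mathcal C=(-1)^{\sum a_ib_i}$.

Conjugation by $\mathcal C$ attaches to each fermion in $X$ the Jordan–Wigner strings of the gaps on its left. Odd operators have zero expectation. Hence
$$\rho^{\rm S}\ \text{is the fermionic reduced density matrix on }X\text{ of the state }\omega(\mathcal C\,\cdot\,\mathcal C).\tag{7}$$

Take $n$ copies of the chain. For $U:\mathbb Z\to SO(n,\mathbb C)$ equal to $1$ outside a finite set, let $\Gamma(U)$ be its second quantization, acting on the replica index and fixing the empty state. Put $Z(U)=\omega^{\otimes n}(\Gamma(U))$. Write $T(U)=PUP$, as an operator on $\operatorname{Ran}P$. The standard Gaussian formula is
$$Z(U)^2=\det T(U).\tag{8}$$

Let $\sigma\in SO(n)$ send the $r$-th basis vector to the next one, and the last to $(-1)^{n-1}$ times the first. Let $U_0=\sigma$ on $X$ and $U_0=1$ elsewhere.

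On occupation states whose $n$ parities in $X$ agree, $\Gamma(U_0)$ is the ordinary cyclic permutation. So, for any even state, its expectation in $n$ copies is the $n$-th moment of the reduced density matrix on $X$. In particular $\operatorname{Tr}(\rho^{\rm F})^n=Z(U_0)>0$.

To apply this to (7), observe that
$$\mathcal C^{\otimes n}\Gamma(U_0)\mathcal C^{\otimes n}=\Gamma(U_0)(-1)^{\sum_{i,r}b_{i,r}(a_{i,r}+a_{i,r-1})}.$$
The exponent is a bilinear form of rank $g$ over $\mathbb F_2$. Its null vectors are those constant in $r$. Its finite Fourier expansion gives
$$\operatorname{Tr}(\rho^{\rm S})^n=2^{-g}\sum_D\epsilon_D\,Z(U_0D).\tag{9}$$
The signs $\epsilon_D$ do not depend on the chain or on $L$. The sum runs over the $4^g$ functions $D$ that equal a diagonal sign matrix of determinant one on each segment $(x_j,x_{j+1})$, $2\le j<2m$, and equal $1$ elsewhere. For $m=2$ this is the expansion of [8, 9].

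### 4.2 Limits of determinant ratios

Let $U^z=h_1^zU_0h_2^z$, where each $h_i^z$ is a finite product of factors $e^{zM}$, with matrix functions $M\in C_c^\infty$. Let $B(z)$ be the same product with $e^{zM}$ replaced by $e^{zT(M)}$, and $U_0$ by $T(U_0)$.

The eigenvalues of $\sigma$ are $e^{i\vartheta}$ with $|\vartheta|\le\pi-\pi/n$. On each eigenspace, $\operatorname{Re}(e^{-i\vartheta/2}U_0)\ge\sin\frac\pi{2n}$. Therefore $T(U_0)^{-1}$ is uniformly bounded, and it converges strongly together with its adjoint.

We claim that $T(U^z)-B(z)$ converges in trace norm, with bounds locally uniform in $z$. Telescoping and Duhamel's formula reduce this to terms
$$T(\varphi V)-T(\varphi)T(V)=(P\varphi P^\perp)(P^\perp VP)$$
and their reverses. Here $\varphi$ is a smooth multiplier, and $V$ is a product of smooth multipliers and possibly $U_0$. By Lemma 3, replacing the first factor by its limit costs $O(L^{-1/2}\sqrt{\log L})$ in trace norm. That limit is trace class, so the claim follows.

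Let $D_+(z)$ and $D_-(z)$ be the entire functions $\det(T(U^z)B(z)^{-1})$, formed with $\Pi$ and $\Pi^\perp$ in place of $P$. The trivial part contributes a factor $1$. Hence
$$e^{-z\sum_M\operatorname{Tr}T(M)}\,\frac{\det T(U^z)}{\det T(U_0)}\longrightarrow\big(D_+(z)D_-(z)\big)^N.\tag{10}$$
Also, $\Pi U^z\Pi$ is Fredholm of index zero on $H_+$, and it is invertible exactly when $D_+(z)\ne0$.

### 4.3 The absolute values

In this subsection $T(U)=\Pi U\Pi$. The computation follows the tau-function ideas of Segal–Wilson and Korotkin [19].

**The surface.** Construct $\Sigma$ from $n$ upper and $n$ lower half-planes. Glue upper sheet $r$ to lower sheet $r'$ along the real segments where $(U_0)_{r'r}\neq0$.

The complement of the graph lying over $[\xi_2,\xi_{2m}]$ is a disc, since it covers a disc with one point of total ramification. So $H_1(\Sigma)$ is the cycle space of that graph.

We may thus identify $H_1(\Sigma,\mathbb R)$ with the real traceless diagonal step functions $t(x)$ on the segments of $[\xi_2,\xi_{2m}]$. The entry $t_r$ is the weight of the edge of upper sheet $r$, oriented from left to right. The functions $D$ in (9) are exactly the $e^{2\pi it}$ with $t\in\frac12H_1(\Sigma,\mathbb Z)/H_1(\Sigma,\mathbb Z)$.

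**The line bundles.** Put $U_t=U_0e^{2\pi it}$. Consider vector functions $u_\pm$, holomorphic on the two half-planes, with $u_-=U_tu_+$ on the real axis. They define sections $u\sqrt{dx}$ of a line bundle $\mathcal L_t$ on $\Sigma$.

This bundle extends over the ramification points, because the monodromy $(-1)^{n-1}$ of $u$ there cancels that of $\sqrt{dx}$. Regular sections satisfy $u=O(|x-\xi_j|^{-(n-1)/2n})$ near $\xi_j$ and $u=O(1/x)$ at infinity. They therefore belong to the Hardy spaces.

The bundle $\mathcal L_0$ is a square root of the canonical bundle, and $e_0$ is by definition its characteristic. A holomorphic section would give an element of $\ker T(U_0)=0$. Riemann's vanishing theorem thus gives $\Theta[e_0]\ne0$.

Choose a canonical homology basis $A_l,B_l$, with normalized differentials $\omega_l$ and period matrix $\tau$. Write $t=\sum(a_lB_l+b_lA_l)$. Relative to $\mathcal L_0$, continuation along a cycle $\gamma$ acquires the factor $e^{-2\pi i\,\gamma\cdot t}$. So for real $z$, the bundle $\mathcal L_{zt}$ has characteristic $e(z)=e_0-z(a,b)$.

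We use the Szegő kernel [20, Ch. II]. If $\Theta[e]\neq0$, the bundle with characteristic $e$ has a section whose only singularity is a simple pole at $w$, namely
$$\frac{\Theta[e](\int_w^x\omega)}{\Theta[e](0)\,E(x,w)}=\Big(\frac1{x-w}+\varpi(w)+O(x-w)\Big)\sqrt{dx\,dw}.\tag{11}$$
Here $E$ is the prime form, and $\varpi(x)\,dx=\sum_l\partial_l\log\Theta[e](0)\,\omega_l$. Write $\varpi_r^\pm$ for $\varpi$ on the upper and lower sheets.

**A smooth factorization.** There are real diagonal $\varphi_1,\varphi_2\in C_c^\infty$, constant near each $\xi_j$, with
$$U_0^{-1}\varphi_1U_0+\varphi_2=2\pi t.\tag{12}$$
Indeed, every traceless diagonal matrix has the form $\sigma^{-1}\phi\sigma-\phi$ with $\phi$ diagonal. So $\varphi_1$ can be chosen to reproduce the jumps of $2\pi t$, and (12) then defines $\varphi_2$. Thus $U_{zt}=e^{iz\varphi_1}U_0e^{iz\varphi_2}$, and this also holds on the lattice for large $L$.

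**Lemma 4.** For this factorization and all real $z$, $\ |D_+(z)|=|\Theta[e(z)]/\Theta[e_0]|$.

*Proof.* The squares of both sides are real analytic, so we may take $z$ small. Put $U=U_{zt}$ and
$$G_1=\Pi^\perp UT(U)^{-1}:H_+\to H_-,\qquad G_2=T(U)^{-1}\Pi U:H_-\to H_+.$$
Differentiating the determinant gives
$$D_+'/D_+=i\operatorname{Tr}(\Pi\varphi_1\Pi^\perp G_1)+i\operatorname{Tr}(G_2\Pi^\perp\varphi_2\Pi).$$

We claim that for diagonal $\varphi\in C_c^\infty$,
$$\operatorname{Tr}(\Pi\varphi\Pi^\perp G_1)=\frac{-1}{2\pi i}\sum_r\int\varphi_r\varpi_r^-\,dx,\qquad \operatorname{Tr}(G_2\Pi^\perp\varphi\Pi)=\frac{-1}{2\pi i}\sum_r\int\varphi_r\varpi_r^+\,dx.\tag{13}$$

First let $\varphi$ have a single nonzero entry $\varphi_r=1/(x-w)$. Let $f$ be the vector function with the same single entry.

- Suppose $\operatorname{Im}w<0$. Then $\Pi\varphi\Pi^\perp$ is the rank-one map $v\mapsto v_r(w)f$ on $H_-$. The section (11) with its pole on lower sheet $r$ satisfies $T(U)u_+=f$, so $u_-=f+G_1f$. The first trace is therefore $(G_1f)_r(w)=\varpi_r^-(w)$. The second is zero.
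- Suppose $\operatorname{Im}w>0$. Then $\Pi^\perp\varphi\Pi$ is the map $v\mapsto v_r(w)f$ on $H_+$. The section with its pole on upper sheet $r$ has $u_+=f-G_2f$. The second trace is $-\varpi_r^+(w)$, and the first is zero.

In both cases Cauchy's formula gives (13).

For general $\varphi$, write $\varphi(x)=\frac1\pi\int\bar\partial\tilde\varphi(w)(x-w)^{-1}d^2w$, using a compactly supported extension with $\bar\partial\tilde\varphi=O(|\operatorname{Im}w|^2)$. The rank-one maps have norm $O(1/|\operatorname{Im}w|)$, so we may integrate (13). This proves the claim.

By the gluing rule and (12),
$$D_+'/D_+=-\int_t\varpi\,dx=-\sum_l(\tau a+b)_l\,\partial_l\log\Theta[e(z)](0).$$
Termwise differentiation of the theta series shows that this differs from $\frac d{dz}\log\Theta[e(z)]$ by a purely imaginary number. Integrate the real parts from $z=0$. ∎

Complex conjugation exchanges $\Pi$ with $\Pi^\perp$ and $t$ with $-t$. For $D=e^{2\pi it}$ as in (9), let $e_D=e_0-(a,b)$. This runs through all half-integer characteristics. The exponential prefactor in (10) has modulus one at $z=1$, so (8), (10) and Lemma 4 give
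$$\frac{|Z(U_0D)|}{Z(U_0)}\longrightarrow\left|\frac{\Theta[e_D]}{\Theta[e_0]}\right|^N.\tag{14}$$
For $N=0$ the limit is $1$.

### 4.4 The signs

It remains to show that every term of (9) that survives in the limit is positive.

**Lemma 5.** Let $U_z$ be a norm-continuous family of bounded complex orthogonal matrix functions on $\mathbb R$. Suppose $T_z=\Pi U_z\Pi$ is Fredholm of index zero on $H_+$. Then the parity of $\dim\ker T_z$ is locally constant. For an orthogonal family $U^z$ as in §4.2, all zeros of $D_+$ have even order.

*Proof.* The bilinear form $(f,v)=\int f^{\mathsf T}v$ is preserved by $U_z$. It vanishes on $H_+$ and on $H_-$, and puts them in duality.

Fix $z_0$ and put $k=\dim\ker T_{z_0}$. The $k$-dimensional space $U_{z_0}\ker T_{z_0}\subset H_-$ annihilates $\operatorname{Ran}T_{z_0}$. So it is dual to any complement $Y$ of that range.

For $z$ near $z_0$, the space $T_z^{-1}Y$ has a basis $f_1(z),\dots,f_k(z)$ that extends a basis of $\ker T_{z_0}$. It is continuous in $z$, and holomorphic if the family is. The functionals $(\,\cdot\,,\Pi^\perp U_zf_b)$ are coordinates on $Y$. Therefore
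$$S_{ab}(z)=(\Pi U_zf_a,\Pi^\perp U_zf_b)$$
is a matrix of the Schur complement of $T_z$.

This matrix is antisymmetric, because $(U_zf_a,U_zf_b)=0$. Hence $\dim\ker T_z=\dim\ker S(z)\equiv k\pmod 2$. In the holomorphic case, $D_+$ is locally a nonvanishing holomorphic multiple of $\det S=(\operatorname{Pf}S)^2$. ∎

Fix $D$. Add two replicas on which $U_0$ and $D$ equal $1$; this changes no value of $Z$.

Every $n\times n$ diagonal sign matrix of determinant one equals $\sigma^{-1}s\sigma s$ for some diagonal sign matrix $s$. Choose such an $s_j$ for the jump of $D$ at $\xi_j$. Then choose $h_1=e^M$, with $M\in C_c^\infty$ real antisymmetric, so that $h_1=s_j\oplus\operatorname{diag}(\det s_j,1)$ near $\xi_j$.

The function $h_2=U_0^{-1}h_1^{-1}U_0D$ is constant near each $\xi_j$. It is thus a smooth loop in $SO(n+2)$, and $U_0D=h_1U_0h_2$. Since $\pi_1(SO(n+2))=\mathbb Z_2$, there are two cases.

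**Case 1: $h_2$ is not contractible.** Deform $h_1$ to $1$, and $h_2$ to a rotation of winding number one in the two extra coordinates. The operator $\Pi h_1U_0h_2\Pi$ stays Fredholm of index zero. At the end its kernel has dimension one, because the rotation splits into scalar symbols of winding numbers $\pm1$.

By Lemma 5, the original kernel is nonzero. Lemma 4 then gives $\Theta[e_D]=0$. By (14), this term disappears in the limit, as $N>0$.

**Case 2: $h_2$ is contractible.** Subdividing a homotopy writes $h_2$ as a finite product of exponentials of real antisymmetric $C_c^\infty$ functions. Use these to define $U^z$ as in §4.2. Then $\operatorname{Tr}T(M)=0$ for each factor on the lattice, and $D_-(z)=\overline{D_+(\bar z)}$.

By Lemma 5, $D_+=G^2$ with $G$ entire and $G(0)=1$. The entire functions $Z(U^z)/Z(U_0)$ are locally bounded and equal $1$ at $z=0$. By (8), (10) and Montel's theorem,
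$$Z(U^z)/Z(U_0)\longrightarrow\big(G(z)\overline{G(\bar z)}\big)^N.$$
At $z=1$ the limit is nonnegative. If $N=0$, it equals $1$.

Finally, we show that $\epsilon_D=1$ in Case 2 by testing (9) on the gapped dimer chain $H=i\sum_x\gamma_{x,2}\gamma_{x+1,1}$. Its spin state is an equal mixture of two opposite product states, so $\operatorname{Tr}(\rho^{\rm S})^n=2^{1-n}$. Each interval has two unpaired Majoranas, so $\operatorname{Tr}(\rho^{\rm F})^n=2^{m(1-n)}$. Equation (9) becomes
$$\sum_D\epsilon_DZ(U_0D)/Z(U_0)=4^g .$$
By (14), each of the $4^g$ summands has modulus tending to $1$. So each summand tends to $1$. In Case 2 we also have $Z(U_0D)/Z(U_0)\to1$ for this chain, which forces $\epsilon_D=1$.

Together with (9) and (14), this proves Theorem B. ∎

## 5. Proof of Theorem C

We show that the state is close to a fixed finite-dimensional state, combined with states each shared by only two adjacent regions. Such states were studied in [23]. The two-region factors affect $S_1^{\rm S}-S_1^{\rm F}$ through only one parity bit, and Kramers–Wannier duality removes that dependence. We may assume $m\ge2$.

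### 5.1 Three lemmas

Index regions modulo $2m$. Region $i$ is $(x_i,x_{i+1})$ for $1\le i<2m$, and region $0$ is the exterior. *Corner* $j$ lies between regions $j-1$ and $j$.

A *system* consists of:

- a Hilbert space with a conjugation;
- a projection $P$ with $\bar P=1-P$;
- real projections $Q_0,\dots,Q_{2m-1}$ summing to $1$, of finite rank for $i\ne0$.

When these finite ranks are even, (7) defines $\Delta=S_1^{\rm S}-S_1^{\rm F}$, with $X$ the union of the odd regions. The choice of sign of each parity operator affects only local unitaries. So isomorphic systems have the same $\Delta$.

**Lemma 6.** If $\sum\|Q_i-Q_i'\|_2\le\eta$ with $\eta$ small, then $|\Delta(P,Q)-\Delta(P,Q')|\le\epsilon(\eta)$. Here $\epsilon(\eta)$ depends only on $m$ and $\eta$, and tends to $0$ with $\eta$.

*Proof.* The unitary polar factor $O$ of $\sum Q_i'Q_i$ is real, intertwines the two partitions, and satisfies $\|O-1\|_2=O(\eta)$. So we may keep $Q$ and instead change $P$ to $P'=O^*PO$. The corresponding Fock vectors satisfy
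$$|\langle\Omega,\Omega'\rangle|^4=\det\nolimits_{\operatorname{Ran}P}(PP'P)\ge1-\|P-P'\|_2^2 .$$
Thus both reduced density matrices change by $O(\eta)$ in trace norm.

Average $\rho^{\rm F}$ and $\rho^{\rm S}$ over conjugation by the $2^m$ products of interval parities. Both averages equal the same $\rho_0$, because $\mathcal C$ commutes with operators that are even in each interval. As in [22], write
$$\Delta=\big(S(\rho_0)-S(\rho^{\rm F})\big)-\big(S(\rho_0)-S(\rho^{\rm S})\big).$$
Each bracket equals $m\log2$ minus the conditional entropy of the averaging label given $X$. By the Alicki–Fannes inequality [21], conditional entropy has a trace-norm modulus of continuity depending only on the number of labels. ∎

A *corner system at $j$* is one with $Q_i=0$ unless $i\in\{j-1,j\}$. Its *type* is the parity of $\operatorname{rank}Q_i$ for an adjacent $i\ne0$. If there are two such $i$, the parities agree, since the total dimension is even.

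**Lemma 7.** Let $\mathcal F$ be a system and $\mathcal K$ a direct sum of corner systems, one at each corner. Suppose all finite ranks in $\mathcal F\oplus\mathcal K$ are even. Then $\Delta(\mathcal F\oplus\mathcal K)$ depends only on $\mathcal F$ and the type $\nu\in\{0,1\}$ at corner $1$. We denote it by $\Delta_\nu(\mathcal F)$.

*Proof.* We first show that adding a corner system of type $0$ preserves $\Delta$. Place its modes next to $x_j$, on their respective sides.

If both regions are bounded, the new modes form a contiguous block in a pure state of definite parity. Jordan–Wigner strings crossing the block contribute only a constant sign. So, up to local unitaries, the new spin state is the tensor product of the old one and the state of the block. If one region is the exterior, the new modes of $X$ lie at one end of $[x_1,x_{2m}]$. The same factorization then holds on $[x_1,x_{2m}]$, because both states are even. In either case, both entropies increase by the entropy of the new modes in $X$.

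Now let $\mathcal K'$ have the same types as $\mathcal K$. Then
$$\Delta(\mathcal F\oplus\mathcal K)=\Delta(\mathcal F\oplus\mathcal K\oplus\mathcal K'\oplus\mathcal K')=\Delta(\mathcal F\oplus\mathcal K').$$
Evenness of the ranks determines all the types from the first. ∎

**Lemma 8 (rounding).** Let real projections $Q_0,\dots,Q_{2m-1}$ sum to $1$, and let $G$ be a real projection. There are real projections $Q_i'$ summing to $G$ with
$$\sum\|Q_i'-GQ_iG\|_2\le C_m\sum\|[G,Q_i]\|_2 .$$

*Proof.* Put $q=\sum iQ_i$ and $\tilde q=GqG+G^\perp qG^\perp$. Let $q'$ be obtained by rounding the spectrum of $\tilde q$ to the nearest integers.

For self-adjoint operators, $\|f(A)-f(B)\|_2\le\operatorname{Lip}(f)\|A-B\|_2$. With $f=\operatorname{dist}(\cdot,\mathbb Z)$ this gives $\|q'-q\|_2\le2\|\tilde q-q\|_2$. Apply it again with Lipschitz functions satisfying $f_i(k)=\delta_{ik}$ on $\mathbb Z$, and take $Q_i'=Gf_i(q')$. ∎

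### 5.2 Localizing at the corners

Now let $Q_i$ be the projections onto the regions of the chain. Choose a smooth multiplier $\chi:\mathbb R\to S^1$ whose argument is nondecreasing with total increase $2\pi$, and which equals $e^{i\pi j/m}$ near $\xi_j$.

On $\operatorname{Ran}P_\infty$, the operator $P_\infty\chi P_\infty$ is unitary on the trivial part. On the chiral part it is Fredholm of index $-N+N=0$. Add a finite-rank operator $A$ on the chiral part to make it invertible.

On the lattice, put $T=P(\chi+A)P$. By Lemma 3, $P-T^*T$ and $P-TT^*$ converge in Hilbert–Schmidt (HS) norm. So $T$ is uniformly invertible on $\operatorname{Ran}P$ for large $L$. Its unitary polar factor $Y$ converges strongly, together with its adjoint, and $YP-P\chi$ converges in HS norm. Telescoping powers and summing Fourier series shows that
$$f(Y)P-Pf(\chi)\ \text{ converges in HS norm for every }f\in C^\infty(S^1).\tag{15}$$

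Divide $S^1$ into $2m$ arcs, with $e^{i\pi j/m}$ in the interior of the $j$-th. Choose the endpoints to avoid the eigenvalues of $\chi$ and $Y$ in the limit space. Let $G_j^+\le P$ be the corresponding spectral projections of $Y$, and put $G_j=G_j^++\overline{G_j^+}$. The $G_j$ are real projections that commute with $P$, sum to $1$, and converge strongly.

If $i\notin\{j-1,j\}$, choose $f$ equal to $1$ on the $j$-th arc and to $0$ on $\chi(\text{region }i)$. Then
$$G_j^+Q_i=G_j^+\big(f(Y)P-Pf(\chi)\big)Q_i.$$
Hence $G_jQ_i$ converges in HS norm whenever region $i$ is not adjacent to corner $j$.

It follows that $G_jQ_iG_{j'}$ converges in HS norm for all $i$ and all $j\ne j'$. Indeed, at most one region is adjacent to both corners, and for that region we can use $\sum_iG_jQ_iG_{j'}=0$. So every $[G_j,Q_i]$ converges in HS norm. All these HS limits vanish on the trivial part.

### 5.3 Extracting a finite system

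Work first in the chiral part of the limit space. Lemma 8, applied to each $G_j$, gives real projections $R_j\le G_j$ such that
$$Q_i-Q_i^0\ \text{ is Hilbert–Schmidt, where }\ Q_i^0=R_i+(G_{i+1}-R_{i+1}).$$

**Claim.** There are real finite-rank projections $E_j\le G_j$, commuting with $P_\infty$, whose ranges contain any prescribed finite set in $\operatorname{Ran}G_j$, and for which $\|[E_j,R_j]\|_2$ is arbitrarily small.

This is the Weyl–von Neumann argument. On $\operatorname{Ran}G_j$, split the involution $2R_j-1$ as $Z_++Z_-$, where $Z_+$ commutes and $Z_-$ anticommutes with the real operator $\mathcal J=i(2P_\infty-1)$. Then $Z_+^2+Z_-^2=1$ and $Z_+Z_-=-Z_-Z_+$. Write
$$Z_+=s_+\cos\Xi,\qquad Z_-=s_-\sin\Xi,\qquad s_\pm=\operatorname{sgn}Z_\pm,\qquad 0\le\Xi\le\tfrac\pi2 .$$
The operators $s_+,s_-,\mathcal J$ pairwise commute or anticommute. They generate a finite-dimensional $*$-algebra $\mathfrak A$ that commutes with $\Xi$.

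Divide $[0,\frac\pi2]$ into $M$ equal intervals $I$. Let $E_j$ project onto the span of all $\mathfrak A\,1_I(\Xi)v$, where $v$ runs over the real and imaginary parts of the prescribed vectors. Then $[E_j,R_j]$ has rank $O(M)$ and norm $O(1/M)$. Its HS norm is $O(M^{-1/2})$, which proves the claim.

Put $E=\sum E_j$ and $G_j'=G_j-E_j$. Prescribing enough vectors makes $\|E^\perp(Q_i-Q_i^0)\|_2$ small. So, for any $\eta>0$, we can arrange that
$$\|[E,Q_i]\|_2<\eta,\qquad\|[G_j',Q_i]\|_2<\eta,\qquad \|G_j'Q_i\|_2<\eta\ \text{ for }i\notin\{j-1,j\}.\tag{16}$$

Lemma 8, applied to $E$, now defines a finite-dimensional system $\mathcal F_\eta$ on $\operatorname{Ran}E$. **Its construction uses only $N$, $\xi$ and $\eta$, and not the chain.**

To return to the lattice, take an orthonormal basis of $\operatorname{Ran}(E_jP_\infty)$. Apply the lattice projection $G_j^+$ to it, orthonormalize, and adjoin the conjugate vectors. This gives real lattice projections $E_j\le G_j$ that commute with $P$ and converge in norm. It also identifies their ranges with the limiting ranges, respecting $P$ and conjugation.

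By §5.2, (16) holds on the lattice for large $L$. On $\operatorname{Ran}E$ use the partition of $\mathcal F_\eta$. On each $\operatorname{Ran}G_j'$ use Lemma 8. For small $\eta$, the rounded projections of nonadjacent regions have norm below $1$, so they vanish.

We obtain a partition $Q'$ with $\sum\|Q_i-Q_i'\|_2=O(\eta)$, such that $(P,Q')$ is the direct sum of $\mathcal F_\eta$ and corner systems. Write $\Delta_L$ for the entropy difference of the chain. After enlarging $\epsilon(\eta)$, Lemmas 6 and 7 give, for large $L$,
$$|\Delta_L-\Delta_{\nu_L}(\mathcal F_\eta)|\le\epsilon(\eta),\qquad \nu_L=\operatorname{Tr}(G_1'Q_1')\bmod 2.\tag{17}$$

The integer $\operatorname{Tr}(G_1'Q_1')$ is the one nearest to $\operatorname{Tr}(G_1'Q_1)$. Indeed, $G_1'$ commutes with $Q_1'$, so
$$|\operatorname{Tr}G_1'(Q_1-Q_1')|\le\operatorname{Tr}\big((1-Q_1')Q_1\big)+\operatorname{Tr}\big(Q_1'(1-Q_1)\big)=\|Q_1-Q_1'\|_2^2 .$$

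### 5.4 Removing the parity ambiguity

Apply the construction to $N$ copies of the critical Ising chain $H=i\sum_{a\in\mathbb Z}\gamma_a\gamma_{a+1}$. In one copy, move every cut to the right by one Majorana operator. This translation is the Kramers–Wannier symmetry. It commutes with $P$, so $\Delta_L$ is unchanged.

The new partition is
$$\tilde Q_i=Q_i-|v_i\rangle\langle v_i|+|v_{i+1}\rangle\langle v_{i+1}|,$$
where $v_j$ is the basis vector immediately to the right of $x_j$ in that copy.

The $v_j$ tend weakly to zero, and $\chi v_j=e^{i\pi j/m}v_j$. By (15), $G_{j'}v_j\to0$ for $j'\neq j$. Also $Ev_j\to0$. Consequently (16) and (17) hold for $\tilde Q$, with the same $\mathcal F_\eta$. However,
$$\operatorname{Tr}G_1'(\tilde Q_1-Q_1)\to-1,$$
so the type $\nu_L$ is reversed. Therefore $|\Delta_0(\mathcal F_\eta)-\Delta_1(\mathcal F_\eta)|\le2\epsilon(\eta)$.

For every chain with the given $N\ge1$, we conclude that
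$$\limsup_{L\to\infty}|\Delta_L-\Delta_0(\mathcal F_\eta)|\le3\epsilon(\eta).$$
Letting $\eta\to0$ shows that $\Delta_L$ converges, and that its limit depends only on $N$ and $\xi$.

Finally, $SL(2,\mathbb R)$ acts on the chiral part by the half-density action. These are real unitaries commuting with $\Pi$. An element close to the identity keeps $\chi$ constant near infinity. It then carries all our choices for $\xi$ to valid choices for the image of $\xi$, with the same $\mathcal F_\eta$ for every $\eta$. So the limit is locally constant on Möbius orbits. The increasing tuples with given cross-ratios form a connected set, and Theorem C follows. ∎
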